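\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\BV}{BV_{\mathrm{loc}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title[Filling cycles of codimension two]{Filling Cycles of Codimension Two and Michael-Simon-Sobolev Inequalities in Manifolds with Ricci Curvature Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

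\subjclass[2020]{Primary 53C21, 49Q15; Secondary 53C23, 58J50}
\keywords{isoperimetric inequality, Michael-Simon inequality, Ricci curvature, Poincar\'e inequality for differential forms}

\begin{abstract}
We prove the Federer-Fleming isoperimetric inequality for cycles of codimension two in oriented manifolds with a lower Ricci curvature bound and noncollapsed volume. In particular, if the Ricci curvature is nonnegative and the volume growth is Euclidean, the $L^1$ Michael-Simon-Sobolev inequality holds on area-minimizing hypersurfaces with arbitrary boundary and multiplicity. The isoperimetric inequality fails for cycles of dimension at least two and codimension at least three. The main tool is an $L^1$ Poincar\'e inequality for $1$-forms, which also gives a uniform spectral gap for the Hodge Laplacian on $1$-forms.
\end{abstract}

\maketitle

\section{Introduction}

This article has an analytic part and a geometric part. In the analytic part, we show that a lower bound on the Ricci curvature and on the volume is enough to approximate a $1$-form $\alpha$ by exact forms, with an $L^1$ error controlled by $d\alpha$. In the geometric part, we read $\alpha$ as a hypersurface and $d\alpha$ as its boundary, and obtain isoperimetric and Michael-Simon-Sobolev inequalities. The motivation comes from the work of S.~Brendle \cite{Bre23} and K.-H.~Wang \cite{Wan24}, which leads one to ask how little curvature control such inequalities need.

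Throughout, $M$ is a complete, connected, oriented Riemannian manifold without boundary, of dimension $N=n+1\geq3$. Our hypothesis is that, for some $v>0$ and $0<R_0\leq\infty$,
\begin{equation}\label{H}
\begin{gathered}
\Ric\geq-(N-1)R_0^{-2},\\
\vol B_r(x)\geq vr^N\quad\text{for all }x\in M\text{ and }r\leq R_0 .
\end{gathered}
\end{equation}
The case $R_0=\infty$ is that of nonnegative Ricci curvature and positive asymptotic volume ratio.

\subsection{A Poincar\'e inequality for $1$-forms}
We refer to Section \ref{Sec_prelim} for forms with measure coefficients.

\begin{theorem}\label{Thm_Poincare}
There are $C,\Lambda,\eta>0$, depending only on $N$ and $v$, with the following property. Let $M$ satisfy \eqref{H}, let $p\in M$ and $r\leq\eta R_0$, and let $\alpha$ be a $1$-form with measure coefficients on $B_{\Lambda r}(p)$. Then there is $\phi\in\BV(B_r(p))$ such that
\[
\int_{B_r(p)}|\alpha-d\phi|\leq Cr\int_{B_{\Lambda r}(p)}|d\alpha| .
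\]
\end{theorem}

The corresponding statement for functions is due to P.~Buser \cite{Bus82}. The difficulty for $1$-forms is that the Weitzenb\"ock formula for the $2$-form $d\alpha$ involves the full curvature tensor. We do not use that formula. We regard $d\alpha$ as a cycle, so that a Lipschitz map increases its mass by at most a fixed factor, however much the map degenerates. This settles the case of almost Euclidean balls. The general case follows by a downward induction on the volume ratio.

The proof draws on the following earlier work.
\begin{itemize}
\item The almost Euclidean case combines the canonical Reifenberg theorem of J.~Cheeger, W.~Jiang and A.~Naber \cite{CJN21} with the homotopy operator of T.~Iwaniec and A.~Lutoborski \cite{IL93}.
\item Point selection followed by blow-up to a cone is a standard scheme in the theory of Cheeger and T.~Colding \cite{CC96,CC97}; see also \cite{CN13}.
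\item Local primitives are glued by a quantitative form of the \v{C}ech-de Rham argument. The obstructions to gluing are removed by a covering argument of M.~Anderson \cite{And90} and by a theorem of A.~Mondino and G.~Wei \cite{MW19}. Around singularities of codimension two, we use a degree argument.
\end{itemize}

\subsection{Isoperimetric and Michael-Simon-Sobolev inequalities}
We write $\M$ for the mass of a current. Integral currents are compactly supported.

\subsubsection{Filling cycles of codimension two}
Our main result is the following.

\begin{theorem}\label{Thm_fill}
There are $C,\epsilon>0$, depending only on $N$ and $v$, with the following property. Let $M^{n+1}$ satisfy \eqref{H}, and let $\Gamma$ be an $(n-1)$-cycle which bounds some integral $n$-current. If $R_0<\infty$, assume that $\M(\Gamma)\leq\epsilon R_0^{n-1}$. Then there is an integral $n$-current $S$ with $\partial S=\Gamma$ and
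\[
\M(S)\leq C\,\M(\Gamma)^{\frac n{n-1}} .
\]
Moreover, $S$ is supported within distance $C\,\M(\Gamma)^{\frac1{n-1}}$ of $\supp\Gamma$.
\end{theorem}

In Euclidean space, this is the inequality of H.~Federer and W.~Fleming \cite{FF60}, whose best constant was found by F.~Almgren \cite{Alm86}. The extensions by M.~Gromov \cite{Gro83} and S.~Wenger \cite{Wen05} rest on cone-type inequalities, which hold for example under nonpositive curvature. Under a lower Ricci bound, the classical case is codimension one; see \cite{Bre23} for the sharp form. Codimension two is as far as the hypothesis \eqref{H} reaches in general:

\begin{proposition}\label{Prop_counter}
Let $2\leq k\leq N-3$. There is a complete Ricci-flat $N$-manifold with Euclidean volume growth, and a family of $k$-cycles $\Gamma_R$ bounding integral currents in it, such that
\[
\M(\Gamma_R)^{-\frac{k+1}k}\,\inf\{\M(S):\partial S=\Gamma_R\}\to\infty\quad\text{as }R\to\infty .
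\]
\end{proposition}

\subsubsection{Nonnegative Ricci curvature}
A locally integral current is \emph{area-minimizing} if each of its compactly supported integral pieces has least mass among integral currents with the same boundary.

\begin{corollary}\label{Cor_MS}
Let $M^{n+1}$ have $\Ric\geq0$ and asymptotic volume ratio $\theta>0$. Let $\Sigma$ be an area-minimizing locally integral $n$-current in $M$. Then every compactly supported Lipschitz function $f\geq0$ satisfies
\[
\Big(\int f^{\frac n{n-1}}\,d\|\Sigma\|\Big)^{\frac{n-1}n}\leq C(n,\theta)\Big(\int|\nabla^\Sigma f|\,d\|\Sigma\|+\int f\,d\|\partial\Sigma\|\Big).
\]
\end{corollary}

No bound is assumed on the multiplicity, on the number of sheets, or on the area ratios of $\Sigma$. The closest earlier results are these.
\begin{itemize}
\item Brendle \cite{Bre23} proved the $L^1$ inequality for all smooth submanifolds under nonnegative sectional curvature. Wang \cite{Wan24}, H.~Ma and J.~Wu \cite{MW24}, and K.-K.~Kwong, J.~Lee and F.~Ricci \cite{KLR26} weakened the assumption to intermediate Ricci bounds. For hypersurfaces, all of these assumptions are strictly stronger than $\Ric\geq0$.
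\item Under $\Ric\geq0$ and $\theta>0$, Q.~Deng \cite{Den26} recently proved an $L^2$ inequality for closed hypersurfaces. L.~Benatti, M.~Fogagnolo and L.~Mazzieri \cite{BFM24} bounded the area of the outward minimizing hull of a closed hypersurface by its total mean curvature.
\item Q.~Ding \cite{Din21} proved Sobolev and Poincar\'e inequalities on minimal graphs over noncollapsed balls with a lower Ricci bound.
\end{itemize}
Our constants come from a compactness argument and are not explicit. We do not prove the $L^1$ inequality for hypersurfaces that are not minimizing; to our knowledge, that problem remains open under $\Ric\geq0$.

\subsubsection{Closed manifolds}
On a closed manifold the inequalities take a global form.

\begin{theorem}\label{Thm_closed}
Let $M^{n+1}$ be closed, with $\Ric\geq-n$, $\diam M\leq D$ and $\vol M\geq v$. There is $C=C(n,D,v)$ such that:
\begin{enumerate}
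\item for every $1$-form $\alpha$ with measure coefficients, there is a closed $\beta$ with $\int_M|\alpha-\beta|\leq C\int_M|d\alpha|$;
\item every $(n-1)$-cycle $\Gamma$ which bounds an integral current bounds one of mass at most $C\,\M(\Gamma)$;
\item the first positive eigenvalue of the Hodge Laplacian on $1$-forms is at least $1/C$.
\end{enumerate}
\end{theorem}

Statement (3) was proved by S.~Honda and Mondino \cite{HM25} for four-manifolds with a two-sided Ricci bound. We know of no earlier proof in general dimension under a lower bound alone.

\subsection{Outline}
Section \ref{Sec_prelim} contains the rounding and gluing lemmas and the facts that we quote about Ricci limit spaces. Theorem \ref{Thm_Poincare} is proved in Section \ref{Sec_Poincare}, and its geometric consequences in Section \ref{Sec_iso}. Proposition \ref{Prop_counter} is proved in the appendix.

\section{Preliminaries}\label{Sec_prelim}

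\subsection{Forms with measure coefficients}
Let $\alpha$ be a $1$-form on an open set of $M$ whose coefficients are Radon measures. We write $|\alpha|$ for its total variation and $d\alpha$ for its distributional differential. If $d\alpha$ is not a measure on $U$, we put $|d\alpha|(U)=\infty$.

The pairing $\omega\mapsto\int\alpha\wedge\omega$ identifies such forms with $n$-currents of locally finite mass. The boundary corresponds to $\pm d\alpha$, and its mass is comparable to $|d\alpha|$ up to dimensional constants. We call $\alpha$ \emph{integral} if the current is locally integer rectifiable. Put
\[
\F(\alpha,U)=\inf\{|\alpha-d\phi|(U):\phi\in\BV(U)\}.
\]
If $U$ is connected and the infimum is finite, it is attained, by $BV$ compactness and lower semicontinuity.

The first lemma is the coarea argument which shows that real and integer fillings agree for hypersurfaces \cite{Fed74,ABL88}.

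\begin{lemma}[Rounding]\label{Lem_round}
Let $\alpha$ be integral on $U$, let $\phi\in\BV(U)$, and put $\phi^\sigma=\lfloor\phi+\sigma\rfloor$. For a.e.\ $\sigma\in(0,1)$, we have $\phi^\sigma\in\BV(U)$ and $d\phi^\sigma$ is integral. For every Borel set $A\subset U$,
\[
\int_0^1|\alpha-d\phi^\sigma|(A)\,d\sigma\leq|\alpha-d\phi|(A).
\]
\end{lemma}
\begin{proof}
The coarea formula gives the first assertion and the bound $\int_0^1|d\phi^\sigma|(A)\,d\sigma\leq|d\phi|(A)$. This proves the inequality away from the rectifiable set $J$ carrying $\alpha$.

Orient $J$, let $m$ be the multiplicity of $\alpha$, and let $\phi^\pm$ be the traces of $\phi$. On $J$, the densities of $d\phi$ and $d\phi^\sigma$ are $\phi^+-\phi^-$ and $j_\sigma=\lfloor\phi^++\sigma\rfloor-\lfloor\phi^-+\sigma\rfloor$. As $\sigma$ varies, $j_\sigma$ takes at most two consecutive integer values and has mean $\phi^+-\phi^-$. Since $m$ is an integer, $m-j_\sigma$ does not change sign. Hence the mean of $|m-j_\sigma|$ is $|m-(\phi^+-\phi^-)|$.
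\end{proof}

\subsection{Gluing local primitives}

\begin{lemma}[Gluing]\label{Lem_glue}
Let $\{U_a\}$ be a locally finite open cover of $U$, with a subordinate locally Lipschitz partition of unity $\{\psi_a\}$ satisfying $|\nabla\psi_a|\leq\ell$. Let $\phi_a\in\BV(U_a)$, and let $c_{ab}$ be constants with $c_{ab}+c_{bc}=c_{ac}$ whenever $U_a\cap U_b\cap U_c\neq\emptyset$. Then the functions $\Phi_b=\sum_a\psi_a(\phi_a-c_{ab})$ on $U_b$ satisfy $\Phi_b-\Phi_{b'}=c_{bb'}$. Their differentials define a closed form $\beta$ on $U$, and
\[
|\alpha-\beta|(U)\leq\sum_a|\alpha-d\phi_a|(U_a)+\ell\sum_{a,b}\int_{U_a\cap U_b}|\phi_a-\phi_b-c_{ab}| .
\]
If $c_{ab}=t_a-t_b$ for some constants $t_a$, then $\beta$ is exact.
\end{lemma}
\begin{proof}
The formula for $\Phi_b-\Phi_{b'}$ follows from the relation between the $c_{ab}$. Since $\sum_ad\psi_a=0$, on $U_b$ we have
\begin{equation}\label{eq_glue}
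\alpha-\beta=\sum_a\psi_a(\alpha-d\phi_a)-\sum_a(\phi_a-\phi_b-c_{ab})\,d\psi_a .
\end{equation}
This gives the estimate. In the last case, the functions $\Phi_b-t_b$ agree on overlaps.
\end{proof}

We shall use Buser's inequality \cite{Bus82}: if $\Ric\geq-(N-1)s^{-2}$ and $r\leq20s$, then
\begin{equation}\label{eq_Buser}
\int_{B_r}|f-f_{B_r}|\leq C(N)\,r\,|df|(B_{2r}),
\end{equation}
where $f_{B_r}$ is the mean of $f$ on $B_r$.

Given $s>0$ and points $x_a$, write $a\sim b$ if $d(x_a,x_b)<2s$. A \emph{cochain} is a family of numbers $c_{ab}$ indexed by the pairs $a\sim b$. For pairwise adjacent indices, not necessarily distinct, put $(\delta c)_{abc}=c_{ab}+c_{bc}-c_{ac}$. A \emph{cocycle} is a cochain with $\delta c=0$, and a \emph{coboundary} is one of the form $t_a-t_b$.

\begin{lemma}\label{Lem_net}
Assume $\Ric\geq-(N-1)s^{-2}$. Let $\{x_a\}$ be $s/4$-separated, with $\vol B_s(x_a)\geq v's^N$. Let $\phi_a\in\BV(B_{20s}(x_a))$ and $e_a=|\alpha-d\phi_a|(B_{20s}(x_a))$. There is a cochain $c$ with the following properties, where $C=C(N,v')$.
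\begin{enumerate}
\item $|(\delta c)_{abc}|\leq Cs^{1-N}(e_a+e_b+e_c)$.
\item If the $\phi_a$ are integer-valued, then so is $c$.
\item For every cocycle $\bar c$, there is a closed form $\beta$ on $U=\bigcup_aB_{3s/4}(x_a)$ with
\[
|\alpha-\beta|(U)\leq C\sum_ae_a+Cs^{N-1}\sum_{a\sim b}|c_{ab}-\bar c_{ab}| .
\]
It has primitives $\Phi_b$ on $U\cap B_s(x_b)$ with $\Phi_b-\Phi_{b'}=\bar c_{bb'}$. In particular, $\beta$ is exact if $\bar c$ is a coboundary.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a\sim b$, let $c_{ab}$ be the mean of $\phi_a-\phi_b$ on $B_{5s}(x_a)$. By \eqref{eq_Buser},
\begin{equation}\label{eq_cab}
\int_{B_{5s}(x_a)}|\phi_a-\phi_b-c_{ab}|\leq Cs(e_a+e_b).
\end{equation}
If the $\phi_a$ are integer-valued, replace $c_{ab}$ by a nearest integer. This at most doubles the integrand, so \eqref{eq_cab} persists. Adding three such estimates on $B_s(x_a)$ gives (1).

For (3), normalize the functions $(7s/8-d(\cdot,x_a))_+$ to a partition of unity on $U$. Each index has boundedly many neighbors, so the gradients are at most $C/s$. Now apply Lemma \ref{Lem_glue} with the constants $\bar c_{ab}$, and use \eqref{eq_cab}.
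\end{proof}

Suppose the balls $B_s(x_a)$ cover a path-connected, locally path-connected subset $Q$ of a geodesic space. Summing a cocycle along subdivided loops defines its \emph{holonomy}, a homomorphism $\pi_1(Q)\to\R$. The cocycle also defines a covering space of $Q$, to which a loop lifts as a loop exactly when its holonomy vanishes. If $a_0\sim a_1\sim\dots\sim a_l=a_0$ and the broken geodesic through the centers lies in $Q$, its holonomy is $\sum_jc_{a_ja_{j+1}}$. A cocycle is a coboundary on a set of indices if and only if these sums vanish for all closed paths in that set.

\subsection{Ricci limit spaces}
Let $\omega_N$ be the volume of the Euclidean unit ball. The next statement is \cite[Theorem 7.10]{CJN21}, rescaled and combined with the almost rigidity of maximal volume and the existence of harmonic splitting maps \cite{Col97,CC96}.

\begin{theorem}[Canonical Reifenberg theorem]\label{Thm_CJN}
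For every $\epsilon>0$ there is $\delta=\delta(N,\epsilon)>0$ with the following property. If $\Ric\geq-(N-1)\delta$ and $\vol B_{40}(p)\geq(1-\delta)\omega_N40^N$, there is a diffeomorphism $u$ from $B_5(p)$ onto an open subset of $\R^N$ such that $u(p)=0$ and
\[
(1-\epsilon)\min\{d(x,x'),d(x,x')^{1+\epsilon}\}\leq|u(x)-u(x')|\leq(1+\epsilon)\,d(x,x').
\]
\end{theorem}

Let $(X,p)$ be a pointed Gromov-Hausdorff limit of complete $N$-manifolds $(M_i,p_i)$ with $\Ric\geq-\epsilon_i\to0$ and $\inf_i\vol B_1(p_i)>0$. Volumes of balls converge to the Hausdorff measures of the limit balls \cite{Col97,CC97}. The ratio $\mathcal H^N(B_s(x))/\omega_Ns^N$ is nonincreasing in $s$, and we denote its limit as $s\to0$ by $\Theta_X(x)\in(0,1]$.

\begin{lemma}\label{Lem_cone}
Suppose that $\mathcal H^N(B_s(x))\geq\theta_*\omega_Ns^N$ for all $x\in X$ and $s>0$, where $0<\theta_*<1$. If $\Sg=\{\Theta_X=\theta_*\}$ is nonempty, then
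\[
X=\R^k\times C(Z),\qquad \Sg=\R^k\times\{o\},\qquad k\leq N-2,
\]
where $C(Z)$ is the metric cone with vertex $o$ over a compact connected space $Z$. If $k=N-2$, then $Z$ is a circle. If $k\leq N-3$, then $Z$ has a universal cover with finite deck group.
\end{lemma}
\begin{proof}
At a point of $\Sg$ the volume ratio is constant, so $X$ is a metric cone with vertex at that point \cite{CC96}. Split off a maximal Euclidean factor. By the cone-splitting principle \cite{CN13}, the other factor has only one vertex, which gives the stated form.

We have $k\neq N$ because $\theta_*<1$. Noncollapsed limits have no half-space as a tangent cone \cite[Theorem 6.2]{CC97}. This excludes $k=N-1$, and shows that the one-dimensional link is a circle when $k=N-2$.

If $d=N-k-1\geq2$, then $C(Z)$ is an $\mathrm{RCD}^*(0,d+1)$ space \cite{Gig13}, so $Z$ is an $\mathrm{RCD}^*(d-1,d)$ space \cite{Ket15}. An $\mathrm{RCD}^*$ space with a positive curvature bound has a universal cover with finite deck group \cite{MW19}.
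\end{proof}

\section{Proof of the Poincar\'e inequality}\label{Sec_Poincare}

Let $V(s)$ be the volume of a ball of radius $s$ in hyperbolic $N$-space. When $\Ric\geq-(N-1)$, the ratio $\Theta(x,s)=\vol B_s(x)/V(s)$ is nonincreasing in $s$. Fix $\theta_0\in(0,1)$, and put
\[
L=2^{N+3}/\theta_0,\qquad L_1=3L+2,\qquad\Lambda=7L_1 .
\]

\begin{definition}
A ball $B_r(p)$ is \emph{$C$-good} if
\[
\F(\alpha,B_r(p))\leq Cr\,|d\alpha|(B_{\Lambda r}(p))
\]
for every $1$-form $\alpha$ with measure coefficients on $B_{\Lambda r}(p)$. This notion is scale invariant.

For $\theta\in[\theta_0,1]$, let $P(\theta)$ be the following statement. There are $C,\eta>0$ such that, whenever $\Ric_M\geq-(N-1)$, $R\leq1$, and $\Theta(x,R)\geq\theta$ for all $x\in B_R(p)$, the ball $B_r(p)$ is $C$-good for every $r\leq\eta R$.
\end{definition}

Theorem \ref{Thm_Poincare} follows from $P(\theta_0)$ with $\theta_0=\min\{1/2,v/V(1)\}$, by scaling to $R_0=1$. If $R_0=\infty$, use an arbitrarily large finite value of $R_0$.

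\subsection{Almost Euclidean balls}

\begin{lemma}\label{Lem_base}
There are $\delta_0,C_0>0$, depending only on $N$, with the following property. If $\Ric\geq-(N-1)$, $R\leq1$ and $\Theta(p,R)\geq1-\delta_0$, then $B_r(p)$ is $C_0$-good for all $r\leq\delta_0R$.
\end{lemma}
\begin{proof}
Rescale so that $r=1$. For small $\delta_0$, Theorem \ref{Thm_CJN} applies with $\epsilon=1/(10N)$. Since $|u|>4$ on $\partial B_{4.9}(p)$, the image of $u$ contains the Euclidean ball of radius $4$ about $0$. Let $B\subset\R^N$ be the concentric ball of radius $3$, so that $u(B_1(p))\subset B$.

Put $a=(u^{-1})^*\alpha$. Up to sign, the $(N-2)$-current $da$ is the push-forward of the current $d\alpha$ by the $2$-Lipschitz map $u$. Hence
\begin{equation}\label{eq_push}
|da|(B)\leq C|d\alpha|(B_5(p)),
\end{equation}
and we may assume this is finite. The homotopy operator of \cite[Section 4]{IL93} gives a decomposition $a=df+b$ on $B$, with
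\[
|b(y)|\leq C\int_B|y-y'|^{1-N}\,d|da|(y').
\]
The decomposition is stated there for forms with integrable coefficients, and it extends to measures by mollification.

Now $\alpha-d(f\circ u)=u^*b$ and $|u^*b|\leq2|b|\circ u$. For $y'=u(x')\in B$, Theorem \ref{Thm_CJN} and Bishop's inequality give
\[
\int_{B_1(p)}|u(x)-y'|^{1-N}\,dx\leq C\int_{B_6(x')}d(x,x')^{-(N-1)(1+\epsilon)}\,dx\leq C,
\]
because $(N-1)(1+\epsilon)<N$. Fubini's theorem and \eqref{eq_push} finish the proof.
\end{proof}

\subsection{Blow-up}
Suppose, for contradiction, that $P(\theta_0)$ fails. Let $\theta_*$ be the supremum of the values for which $P(\theta)$ fails. Then $\theta_*<1$ by Lemma \ref{Lem_base}, and $P(\theta)$ holds for $\theta>\theta_*$.

Choose failing values $\theta_i\to\theta_*$. There are manifolds $M_i$, points $p_i'$ and radii $R_i\leq1$ such that $\Theta(\cdot,R_i)\geq\theta_i$ on $B_{R_i}(p_i')$, while some ball centered at $p_i'$ of radius at most $R_i/i^2$ is not $i$-good.

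Start from this ball and repeat the following step as long as possible. Replace the current ball $B_r(x)$ by a ball which is not $i$-good, has radius at most $r/2$, and has center within distance $ir$ of $x$. The centers remain within $2R_i/i$ of $p_i'$. For $i\geq C_0$ the process stops, since by Lemma \ref{Lem_base} all sufficiently small balls centered in a compact set are $C_0$-good. Rescale the last ball to have radius $1$, and call its center $p_i$. We obtain:
\begin{align}
&B_1(p_i)\text{ is not $i$-good};\label{eq_bad}\\
&B_r(x)\text{ is $i$-good whenever }r\leq1/2\text{ and }d(x,p_i)\leq i.\label{eq_small}
\end{align}

Pass to a subsequence so that $(M_i,p_i)\to(X,p)$, and realize the convergence in a common metric space. The limit satisfies the hypothesis of Lemma \ref{Lem_cone}. Let $\Sg$ be as in that lemma. A \emph{lift} of $x\in X$ is a sequence $x^i\in M_i$ converging to $x$.

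\begin{lemma}\label{Lem_offaxis}
Let $Q\subset X\setminus\Sg$ be compact. There are $s_Q,C_Q>0$ such that, for large $i$, every ball in $M_i$ of radius at most $s_Q$ with center within $s_Q$ of $Q$ is $C_Q$-good.
\end{lemma}
\begin{proof}
Let $x\in Q$ and choose $\theta_*<\theta<\Theta_X(x)$. The volume ratio of $B_s(x)$ exceeds $\theta$ for some $s>0$. By volume convergence, there is $R\in(0,s)$ such that, for large $i$, all balls of radius $s$ centered in $B_{2R}(x^i)$ have volume ratio at least $\theta$. By monotonicity, the same holds at radius $R$. Thus $P(\theta)$ applies at every point of $B_R(x^i)$. Now cover $Q$ by finitely many such neighborhoods.
\end{proof}

Let $\alpha$ be a $1$-form with measure coefficients on $B_\Lambda(p_i)$, and assume that
\[
E=|d\alpha|(B_\Lambda(p_i))<\infty .
\]
We shall prove that $\F(\alpha,B_1(p_i))\leq iE$ for large $i$, which contradicts \eqref{eq_bad}. Below, constants $C$ do not depend on $i$ or $\alpha$, and the meaning of ``large $i$'' does not depend on $\alpha$.

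\subsection{Primitives away from $\Sg$}
We use the following construction twice. Let $Q'\subset Q$ be compact subsets of $B_{6L_1}(p)\setminus\Sg$. Take $s>0$ small, with $20s<s_Q$ and $20\Lambda s<1$. Choose a finite $s/3$-separated set $\{x_a\}_{a\in I}\subset Q$ such that the balls $B_{s/2}(x_a)$ cover $Q$. By perturbing $s$, arrange that no distance $d(x_a,x_b)$ equals $2s$. For large $i$, the points $x_a$ and their lifts then have the same adjacency relation.

By Lemma \ref{Lem_offaxis}, there are functions $\phi_a$ on $B_{20s}(x_a^i)$ with $e_a\leq CE$. The cochain $c$ of Lemma \ref{Lem_net} satisfies $|\delta c|\leq CE$. Since $\delta$ is a linear map between finite-dimensional spaces and does not depend on $i$, there is a cocycle $\bar c$ with
\begin{equation}\label{eq_cbar}
|c-\bar c|\leq CE .
\end{equation}
Put
\[
I'=\{a\in I:B_{s/2}(x_a)\cap Q'\neq\emptyset\},\qquad U_i=\bigcup_{a\in I'}B_{3s/4}(x_a^i).
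\]
For large $i$, the set $U_i$ contains all points of $M_i$ within $s/8$ of $Q'$. Lemma \ref{Lem_net}(3) shows:
\begin{equation}\label{eq_goal}
\begin{gathered}
\text{if $c|_{I'}$ lies within $CE$ of a coboundary,}\\
\text{then }\F(\alpha,U_i)\leq CE .
\end{gathered}
\end{equation}

\begin{lemma}\label{Lem_far}
If $\Sg\cap\overline B_{3L}(p)=\emptyset$, then $\F(\alpha,B_1(p_i))\leq CE$ for large $i$.
\end{lemma}
\begin{proof}
Take $Q=\overline B_{3L}(p)$ and $Q'=\overline B_2(p)$. For large $i$, the balls $B_s(x_a^i)$ cover $B_{3L}(p_i)$, so $\bar c$ has a holonomy there. By \eqref{eq_goal}, it suffices to show that $\bar c$ is a coboundary on $I'$.

If it is not, some loop in $B_3(p_i)$ has nonzero holonomy. Cut this loop into arcs of length at most $1$, and join their endpoints to $p_i$ by minimizing geodesics. One of the resulting loops has length at most $7$ and nonzero holonomy. Consider the cover of $B_{3L}(p_i)$ given by the kernel of the holonomy. The loop defines a deck transformation of infinite order, which moves a lift $\hat p$ of $p_i$ by at most $7$.

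Every point of $B_L(p_i)$ therefore has more than $L/7$ preimages in $B_{2L}(\hat p)$. This ball has compact closure, so Bishop's inequality applies to it and gives
\[
\frac L7\,\theta_0\,\omega_NL^N\leq\vol B_{2L}(\hat p)\leq(1+o(1))\,\omega_N(2L)^N .
\]
This is impossible for large $i$, since $L\theta_0=2^{N+3}$.
\end{proof}

In the situation of Lemma \ref{Lem_far}, we already have the contradiction. From now on, assume that there is $q\in\Sg$ with $d(p,q)\leq3L$. Write $X=\R^k\times C(Z)$ with $q=(0,o)$. Let $y$ be the coordinate on $\R^k$, and let $t$ be the distance to $\Sg$. Then $\overline B_2(p)\subset\{|y|\leq L_1,\ t\leq L_1\}$.

Fix $0<\rho<1/(20\Lambda)$, to be chosen later, and apply the construction to
\begin{align*}
Q&=\{|y|\leq3L_1,\ \rho/8\leq t\leq3L_1\},\\
Q'&=\{|y|\leq2L_1,\ \rho/4\leq t\leq2L_1\}.
\end{align*}
Take $s$ so small that $B_{5s}(x_a)\subset Q$ for all $a\in I'$.

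\begin{lemma}\label{Lem_outer}
For large $i$, we have $\F(\alpha,U_i)\leq C(\rho)E$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\rho$. Consider the holonomy of $\bar c$ on $Q$, and note that $Q$ deformation retracts onto a copy of $Z$.

Suppose $k\leq N-3$. The holonomy on $Z$ comes from a covering space, so it factors through the deck group of the universal cover. That group is finite, so the holonomy vanishes. Hence $\bar c$ is a coboundary on $I'$, and \eqref{eq_goal} applies.

Suppose $k=N-2$. Let $\gamma:X\setminus\Sg\to\R/\Z$ be the normalized angle. For $a\in I'$, choose a real branch $\gamma_a$ of $\gamma$ on $B_{5s}(x_a)$. We may assume that its oscillation is less than $1/10$. The integer cocycle $\gamma_{ab}=\gamma_a-\gamma_b$ has holonomy $\pm1$ around $Z$. Thus there are $h\in\R$ and constants $t_a$ with
\[
\bar c_{ab}=h\gamma_{ab}+t_a-t_b\quad\text{on }I'.
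\]
By \eqref{eq_cbar} and \eqref{eq_goal}, it suffices to prove $|h|\leq CE$.

Choose smooth maps $y^i,t^i$ on $B_{10}(q^i)$ with uniformly bounded gradients, converging uniformly to $y,t$. Also choose a smooth circle-valued function $\gamma^i$ on $\bigcup_{a\in I'}B_s(x_a^i)$, converging uniformly to $\gamma$. These exist by Lipschitz extension in the common metric space, followed by smoothing. For large $i$, the function $\gamma^i$ has branches $\gamma^i_a$ on $B_s(x_a^i)$ with $\gamma^i_a-\gamma^i_b=\gamma_{ab}$.

Let $\beta$ and $\Phi_b$ be given by Lemma \ref{Lem_net}(3) for $\bar c|_{I'}$. The functions $\Phi_b-h\gamma_b^i-t_b$ agree on overlaps, and so define a function $\Phi$ on $U_i$. Hence
\begin{equation}\label{eq_h}
|\alpha-h\,d\gamma^i-d\Phi|(U_i)\leq CE .
\end{equation}

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\zeta$ be smooth and supported in the unit ball of $\R^{N-2}$, with integral $1$. Put
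\[
\omega=\chi(t^i)\,\zeta(y^i)\,dy_1^i\wedge\dots\wedge dy_{N-2}^i .
\]
This form is compactly supported in $B_{10}(q^i)$, and $|\omega|+|d\omega|\leq C$. Although the support of $\omega$ reaches the region near $\Sg$, the form $d\omega$ is compactly supported in $U_i$. We have
\[
\Big|\int\alpha\wedge d\omega\Big|=\Big|\int d\alpha\wedge\omega\Big|\leq CE,\qquad\int d\Phi\wedge d\omega=0 .
\]
Together with \eqref{eq_h}, this gives
\[
|h|\,\Big|\int d\gamma^i\wedge d\omega\Big|\leq CE .
\]

Let $W=\{|y|<2\}\times(1/2,3)\times\R/\Z$ and $F_i=(y^i,t^i,\gamma^i)$. For large $i$, the map $F_i:F_i^{-1}(W)\to W$ is proper, and the last integral equals its degree up to sign. We claim that this degree is $\pm1$.

Let $F=(y,t,\gamma)$, and pick $x_0\in X$ with $F(x_0)\in W$. The space $X$ is flat near $x_0$. By volume convergence and Theorem \ref{Thm_CJN}, there are charts $u_i$ on balls of a fixed radius about $x_0^i$, with $\epsilon\to0$. Along any subsequence, a further subsequence converges to an isometric chart $u$. Then $F_i\circ u_i^{-1}$ converges uniformly to the diffeomorphism $F\circ u^{-1}$ on a small closed Euclidean ball. For large $i$, all preimages of $F(x_0)$ under $F_i$ lie in the part of $M_i$ corresponding to the interior of that ball. Homotopy invariance of the degree proves the claim. Therefore $|h|\leq CE$.
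\end{proof}

\subsection{Extension across $\Sg$}
It remains to fill in a tube of radius about $\rho$ around $\Sg$. There we know only \eqref{eq_small}, whose constant is $i$. However, that constant comes multiplied by the radius, and the gluing has a cost independent of $\rho$ because $X$ is a cone.

\begin{lemma}\label{Lem_axis}
There is $K$, independent of $\rho$, $i$ and $\alpha$, such that for $i$ large depending on $\rho$,
\[
\F(\alpha,B_1(p_i))\leq\big(C(\rho)+K\rho\,i\big)E .
\]
\end{lemma}
\begin{proof}
Constants $K$ in this proof do not depend on $\rho$, $i$ or $\alpha$. By Lemma \ref{Lem_outer}, there is $\phi_0$ on $U_i$ with
\[
e_0=|\alpha-d\phi_0|(U_i)\leq C(\rho)E .
\]
Let $\{y_j\}_{j\geq1}$ be a maximal $\rho$-separated subset of $\{|y|\leq L_1+1\}$, and put $q_j=(y_j,o)$. By \eqref{eq_small}, there are functions $\phi_j$ on $B_{20\rho}(q_j^i)$ with
\[
e_j=|\alpha-d\phi_j|(B_{20\rho}(q_j^i))\leq20\rho\,i\,|d\alpha|(B_{20\Lambda\rho}(q_j^i)).
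\]
The balls on the right lie in $B_\Lambda(p_i)$ and have overlap at most $K$. Hence
\begin{equation}\label{eq_sumej}
\sum_{j\geq1}e_j\leq K\rho\,iE .
\end{equation}
Put $e_j'=e_j+|\alpha-d\phi_0|(U_i\cap B_{8\rho}(q_j^i))$. Then $\sum_je_j'\leq\sum_je_j+Ke_0$.

\emph{Step 1: comparing $\phi_j$ with $\phi_0$.}
The set $G=\{|y|\leq5,\ 1/2\leq t\leq5\}\subset X$ is compact and connected, and does not depend on $\rho$. Cover it once and for all by finitely many balls of radius $1/100$ centered in $G$. Dilate this cover by $\rho$, translate it by $y_j$, and lift the centers to $M_i$. Let $A_j$ be the union of the balls of radius $\rho/50$ about the lifted centers.

The concentric balls of radius $\rho/10$ lie in $U_i\cap B_{8\rho}(q_j^i)$. Apply \eqref{eq_Buser} to $\phi_j-\phi_0$ on the concentric balls of radius $\rho/20$. Compare the means along chains of intersecting balls. These chains have bounded length, and all the volumes are comparable to $\rho^N$. After adding a constant to $\phi_j$, we get
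\begin{equation}\label{eq_j0}
\int_{A_j}|\phi_j-\phi_0|\leq K\rho\,e_j' .
\end{equation}

\emph{Step 2: comparing $\phi_j$ with $\phi_l$.}
Suppose $d(q_j^i,q_l^i)<8\rho$. Choose a point of $X$ with $y=(y_j+y_l)/2$ and $t=2\rho$. For large $i$, the ball of radius $\rho/2$ about its lift lies in $A_j\cap A_l\cap B_{5\rho}(q_j^i)$. On this ball, \eqref{eq_j0} controls the integral of $|\phi_j-\phi_l|$. Applying \eqref{eq_Buser} on $B_{5\rho}(q_j^i)$ then gives
\begin{equation}\label{eq_jl}
\int_{B_{5\rho}(q_j^i)}|\phi_j-\phi_l|\leq K\rho\,(e_j'+e_l').
\end{equation}

\emph{Step 3: gluing.}
Let $\tau$ be the distance to $\Sg$ in the common metric space. Cover $B_1(p_i)$ by its intersections $O_0$ and $O_j$ with $\{\tau>3\rho/4\}$ and $B_{4\rho}(q_j^i)$, respectively. For large $i$, we have $O_0\subset U_i$ and $O_0\cap O_j\subset A_j$.

The functions
\[
\min\{\rho,(\tau-\rho)_+\}\qquad\text{and}\qquad\big(3\rho-d(\cdot,q_j^i)\big)_+,\quad j\geq1,
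\]
have sum at least $\rho/2$ on $B_1(p_i)$. Indeed, a point with $\tau\leq3\rho/2$ lies within $2\rho$ of some $q_j^i$. They therefore normalize to a subordinate partition of unity with gradients at most $K/\rho$. Apply Lemma \ref{Lem_glue} with all $c_{ab}=0$. By \eqref{eq_j0} and \eqref{eq_jl},
\[
\F(\alpha,B_1(p_i))\leq K\Big(e_0+\sum_{j\geq1}e_j\Big).
\]
The lemma follows from \eqref{eq_sumej}.
\end{proof}

Choose $\rho$ so that $K\rho\leq1/2$, and then take $i\geq2C(\rho)$ large. Lemma \ref{Lem_axis} shows that $B_1(p_i)$ is $i$-good, which contradicts \eqref{eq_bad}. Thus $P(\theta_0)$ holds, and Theorem \ref{Thm_Poincare} is proved.

\section{Proofs of the isoperimetric and Michael-Simon-Sobolev inequalities}\label{Sec_iso}

\subsection{Filling cycles of codimension two}
We glue integer-valued primitives at a scale where the failure of the cocycle condition is less than $1$. Since that failure is an integer, it vanishes.

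\begin{proof}[Proof of Theorem \ref{Thm_fill}]
Let $\alpha$ be the integral $1$-form corresponding to a current with boundary $\Gamma$. Let $m=\M(\Gamma)$, which we may assume to be positive and finite. For a small $\kappa=\kappa(N,v)$ to be chosen, define $s$ by
\[
m=\kappa s^{N-2}.
\]
Once $\kappa$ is fixed, we take $\epsilon$ so small that $20s\leq\min\{\eta,1\}R_0$.

Let $\{x_a\}$ be a maximal $s/2$-separated subset of $M$. By Theorem \ref{Thm_Poincare} and Lemma \ref{Lem_round}, there are integer-valued functions $\phi_a$ on $B_{20s}(x_a)$ with
\[
e_a\leq Cs\,|d\alpha|(B_{20\Lambda s}(x_a)).
\]
The enlarged balls have bounded overlap, so $\sum_ae_a\leq Csm$. The cochain $c$ of Lemma \ref{Lem_net} is integer-valued, and
\[
|\delta c|\leq Cs^{2-N}m=C\kappa .
\]
Choose $\kappa$ so that $C\kappa<1$. Then $c$ is a cocycle.

Lemma \ref{Lem_net}(3), with $\bar c=c$, gives a closed form $\beta$ on $M$ with $|\alpha-\beta|(M)\leq Csm$. Its local primitives $\Phi_b$ differ by integers. By \eqref{eq_glue} and \eqref{eq_cab}, $\alpha-\beta$ vanishes at distance greater than $(20\Lambda+1)s$ from $\supp\Gamma$.

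Because the $\Phi_b$ differ by integers, the forms $d\lfloor\Phi_b+\sigma\rfloor$ agree on overlaps. For a.e.\ $\sigma$, they define a closed integral form $\beta_\sigma$ on $M$. By Lemma \ref{Lem_round}, for every Borel set $A$,
\begin{equation}\label{eq_sigma}
\int_0^1|\alpha-\beta_\sigma|(A)\,d\sigma\leq|\alpha-\beta|(A).
\end{equation}
For a suitable $\sigma$, the current $S$ corresponding to $\alpha-\beta_\sigma$ is thus integral and has boundary $\Gamma$. It is supported within $(20\Lambda+1)s$ of $\supp\Gamma$, and
\[
\M(S)\leq Csm=C\kappa^{-\frac1{n-1}}\,m^{\frac n{n-1}} .\qedhere
\]
\end{proof}

\subsection{Manifolds with nonnegative Ricci curvature}

\begin{proof}[Proof of Corollary \ref{Cor_MS}]
By the Bishop-Gromov inequality, \eqref{H} holds with $R_0=\infty$ and $v=\theta\omega_N$. For a.e.\ $t>0$, the restriction $\Sigma_t$ of $\Sigma$ to $\{f>t\}$ is an integral current. It has least mass for its boundary, so Theorem \ref{Thm_fill} gives
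\[
\M(\Sigma_t)^{\frac{n-1}n}\leq C\,\M(\partial\Sigma_t).
\]
The slicing formula gives
\[
\int_0^\infty\M(\partial\Sigma_t)\,dt\leq\int|\nabla^\Sigma f|\,d\|\Sigma\|+\int f\,d\|\partial\Sigma\| .
\]
Finally, by Minkowski's integral inequality,
\[
\|f\|_{L^{n/(n-1)}(\|\Sigma\|)}\leq\int_0^\infty\M(\Sigma_t)^{\frac{n-1}n}\,dt .\qedhere
\]
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{Thm_closed}]
By the Bishop-Gromov inequality, \eqref{H} holds with $R_0=1$ and a volume constant depending on $n,D,v$. Put $s=\min\{\eta,1\}/20$, and let $\{x_a\}$ be a maximal $s/2$-separated set. Its cardinality is bounded, so only finitely many adjacency relations can occur.

(1) Let $E=|d\alpha|(M)$. Theorem \ref{Thm_Poincare} and Lemma \ref{Lem_net} give a cochain $c$ with $|\delta c|\leq CE$. By linear algebra, there is a cocycle $\bar c$ with $|c-\bar c|\leq CE$. The constant is uniform because there are finitely many possible maps $\delta$. Lemma \ref{Lem_net}(3) now gives $\beta$.

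(2) If $\M(\Gamma)\leq\epsilon$, this follows from Theorem \ref{Thm_fill}. Otherwise, let $\alpha$ be an integral form corresponding to a filling of $\Gamma$, and take $\bar c$ as in (1). Since $\delta$ has integer entries, the integer cocycles form a lattice of full rank in $\ker\delta$. So there is an integer cocycle $c'$ with $|\bar c-c'|\leq C$.

Lemma \ref{Lem_net}(3), applied to $c'$, gives a closed form $\beta$ whose local primitives differ by integers, with
\[
|\alpha-\beta|(M)\leq C(\M(\Gamma)+1)\leq C(1+\epsilon^{-1})\,\M(\Gamma).
\]
Rounding as in \eqref{eq_sigma} produces the required filling.

(3) By the Hodge decomposition, it suffices to consider exact and coexact eigenforms. Exact eigenforms correspond to eigenfunctions, whose positive eigenvalues are bounded below by \cite{LY80}.

Let $\alpha$ be a coexact eigenform with eigenvalue $\lambda\leq1$. The Bochner formula for $1$-forms and Moser iteration give $\|\alpha\|_\infty\leq C\|\alpha\|_2$ \cite{Li80}. Let $\beta$ be given by (1). Since $\alpha$ is smooth and coexact, it pairs to zero with $\beta$. Therefore
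\[
\|\alpha\|_2^2=\int_M\langle\alpha,\alpha-\beta\rangle\leq C\|\alpha\|_\infty\|d\alpha\|_1\leq C\|\alpha\|_2\|d\alpha\|_2=C\sqrt\lambda\,\|\alpha\|_2^2 .
\]
This is the lower bound on $\lambda$.
\end{proof}

\appendix
\section{Cycles of higher codimension}

\begin{proof}[Proof of Proposition \ref{Prop_counter}]
Let $Y$ be the Eguchi-Hanson manifold \cite{EH79}. It is a complete Ricci-flat K\"ahler surface with Euclidean volume growth, and it contains a holomorphic sphere $S_0$. Let $\Omega$ be its K\"ahler form, so that $\int_{S_0}\Omega>0$.

Put $M=Y\times\R^{N-4}$. Since $k-1\leq N-4$, we can take a ball $D_R$ of radius $R$ in a subspace $\R^{k-1}\subset\R^{N-4}$. Let $\Gamma_R=\partial(S_0\times D_R)$. Then $\M(\Gamma_R)=cR^{k-2}$ for some $c>0$.

The form $\Omega\wedge dx_1\wedge\dots\wedge dx_{k-1}$ is bounded and exact. By Stokes' theorem, it has the same integral over every filling $S$ of $\Gamma_R$ as over $S_0\times D_R$. Hence $\M(S)\geq c'R^{k-1}$ with $c'>0$. On the other hand, $\M(\Gamma_R)^{(k+1)/k}$ is a constant multiple of $R^{k-1-2/k}$.
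\end{proof}

The volume assumption in Theorem \ref{Thm_fill} is also necessary. In the product of $\R^2$ with a flat $(N-2)$-torus, take two oppositely oriented copies of the torus at distance $R$. This cycle has fixed mass, while the same Stokes argument shows that its fillings have mass at least a constant times $R$.

\end{document}
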